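\documentclass[reqno,12pt]{amsart}
\usepackage{amsfonts,amssymb}
\renewcommand{\phi}{\varphi}
\newcommand{\bbC}{\mathbb C}
\newcommand{\bbQ}{\mathbb Q}
\newcommand{\bbZ}{\mathbb Z}
\newcommand{\bbD}{\mathbb D}
\newcommand{\CO}{\mathcal O}
\newcommand{\CR}{\mathcal R}
\newcommand{\CX}{\mathcal X}
\newcommand{\CS}{\mathcal S}
\newcommand{\CN}{\mathcal N}
\newcommand{\CL}{\mathcal L}
\newcommand{\Lg}{{\mathfrak g}}
\newcommand{\Lh}{{\mathfrak h}}
\newcommand{\Ll}{{\mathfrak l}}
\newcommand{\Ln}{{\mathfrak n}}
\newcommand{\La}{{\mathfrak a}}
\newcommand{\Lp}{{\mathfrak p}}
\newcommand{\reg}{{\rm reg}}
\newcommand{\quot}{/\!\!/}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\depth}{depth}
\DeclareMathOperator{\GL}{GL}

\newtheorem*{Theor*}{Theorem}
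\newtheorem*{MainLemma*}{Basic Lemma}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\title{Linear connections on log terminal varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the reflexive sheaves on a log terminal singularity that admit a
connection over the smooth locus: they are those that become free on a finite
quasi-\'etale cover. In particular, the smooth locus of a log terminal
singularity, for instance of a symplectic one, admits a linear connection only
in the case of a quotient singularity. Neither flatness nor symmetry is assumed.
\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal complex algebraic variety with smooth locus $X_\reg$.
When does $X_\reg$, or more generally a vector bundle on it, carry a holomorphic
connection? Pikulin and Tevelev~\cite{PT} answered this for the tangent bundles
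of nilpotent orbits of simple groups and of their coverings. They considered
invariant connections, but any connection can be made invariant by averaging.
The only non-zero orbit that has one is the minimal orbit of the symplectic
group, whose closure is $\bbC^{2n}/\pm1$. We show that this is an instance of a
property of singularities, which has nothing to do with the group.

A normal variety $X$ is of {\em klt type} if $(X,\Delta)$ is Kawamata log
terminal for some $\bbQ$-divisor $\Delta\ge0$. Locally this class contains all
symplectic varieties~\cite{Bea}, toric varieties, and quotients of smooth affine
varieties by reductive groups~\cite{BGLM}. A finite cover is {\em quasi-\'etale}
if it is \'etale in codimension one. We prove the following.

\begin{Theor*}
Let $X$ be a variety of klt type, $x\in X$ a point, and $E$ a reflexive coherent
sheaf on $X$. Then the following conditions are equivalent:
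\begin{itemize}
\item[(a)] $E$ has a holomorphic connection over the smooth part of an analytic
neighbourhood of $x${\em;}
\item[(b)] $E$ has a flat holomorphic connection with finite monodromy over the
smooth part of an analytic neighbourhood of $x${\em;}
\item[(c)] there are an \'etale neighbourhood $U$ of $x$ and a finite
quasi-\'etale Galois cover $V\to U$ such that the reflexive pull-back of $E$ to
$V$ is free.
\end{itemize}
\end{Theor*}

For the tangent sheaf this means that {\em a singularity of klt type has a linear
connection on its smooth locus if and only if it is a quotient singularity}.
Some restriction on $X$ is necessary. The cone over a polarized abelian variety
is log canonical and is not a quotient singularity, but its smooth locus has a
flat linear connection, because theta factors are exponentials of affine
functions.

Sheaves that are {\em assumed} to be flat were treated by Greb, Kebekus, and
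Peternell~\cite{GKP}, and the corresponding criterion for quotient singularities
is \cite[Corollary~1.16]{GKP}; see also \cite[Theorem~5.2]{CGGN} and~\cite{Br}.
The new point is the implication (a)$\Rightarrow$(b). It answers positively the
local form of Atiyah's question~\cite{At} whether a bundle with a holomorphic
connection also has a flat one. In the global form a positive answer is known,
for example, on rationally connected~\cite{LS} and on Calabi--Yau~\cite{BD}
manifolds. The local problem was studied by Eriksen and Gustavsen~\cite{EG} for
Cohen--Macaulay modules. They showed that over a simple singularity of dimension
at least three only free modules of this kind have connections, and they
conjectured that in dimension at least two the canonical module has a connection
only if the singularity is $\bbQ$-Gorenstein. For singularities of klt type their
conjecture follows from the rank one case of the Theorem.

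In~\cite{PT} a one-parameter subgroup is used to make the connection homogeneous,
after which it turns out to be flat. We create such a subgroup by degenerating
$X$ to a cone. In \S1 we collect some facts on connections and show that the
cotangent sheaf of this cone is negative. In \S2 we prove the Basic Lemma, which
says that a sheaf with a connection loses no sections when it is restricted to a
log terminal divisor. Its proof rests on the simultaneous resolution of the
subregular Slodowy slice. In \S3 we degenerate the sheaf together with its
connection and find that the limit is flat. In \S4 the Basic Lemma carries the
flat structure back from the cone to $X$. Applications are given in \S5.

\section*{\S1. Basics on connections and cones}

We follow the terminology of~\cite{KM}. We shall often use that varieties of klt
type are Cohen--Macaulay, that in dimension two they have quotient
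singularities, and that klt and plt pairs remain such on finite covers that are
crepant for them \cite[5.20]{KM}.

An open subset is {\em big} if its complement is a subvariety of codimension at
least two. We write $f^{[*]}E=(f^*E)^{**}$ and
$\Omega^{[p]}=(\Omega^p)^{**}$, and $E|_S$ always means $E\otimes\CO_S$.
By a {\em connection} on a reflexive sheaf $E$ on a normal variety, or on a normal
complex space, we mean a connection on its restriction to a smooth big open
subset. Equivalently, it is a map $\nabla:E\to(E\otimes\Omega^1)^{**}$ satisfying
the Leibniz rule. It need not be flat. If $\pi:X'\to X$ is finite and surjective,
then $\pi^{[*]}E$ inherits a connection, and $E$ is a direct summand of
$\pi_*\pi^{[*]}E$.

The first two lemmas are standard.

\begin{Lemma}\label{free}
{\em(i)} A reflexive sheaf with a connection is locally free on the smooth locus.

{\em(ii)} A horizontal isomorphism between two reflexive sheaves with connections,
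defined outside a nowhere dense analytic subset, extends to an isomorphism.
\end{Lemma}

\begin{proof}
(i) Let $e_i$ be minimal generators at a smooth point. If they satisfy a non-zero
relation $\sum f_ie_i=0$, take one with the least order of vanishing. This order
is positive. Applying $\nabla_{\partial/\partial z}$ for a suitable coordinate $z$
gives a relation of smaller order, a contradiction.

(ii) It suffices to extend the isomorphism $\phi$ and its inverse across a general
point of a divisor $\{z=0\}$. There both sheaves are free and
$\partial\phi/\partial z=\phi A-B\phi$ with holomorphic matrices $A,B$. Solutions
of this linear equation have no singularities.
\end{proof}

\begin{Lemma}\label{alg}
Let $E$ be a reflexive sheaf on a normal variety $X$. If $E$ has a holomorphic
connection near $x$, then it has an algebraic connection on a Zariski
neighbourhood of $x$. If this holds at every point and $X$ is affine, then $E$ has
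an algebraic connection on $X$.
\end{Lemma}

\begin{proof}
Let $J$ be the reflexive extension to $X$ of the sheaf of $1$-jets of
$E|_{X_\reg}$. Connections are the right inverses of the projection $J\to E$. So
one exists near $x$ exactly when the identity lies in the image of
${\mathcal Hom}(E,J)\to{\mathcal Hom}(E,E)$ at $x$. This is a map of coherent
sheaves, and the analytic local ring is faithfully flat over the algebraic one.
Both assertions follow.
\end{proof}

A {\em cone} is a variety $C=\Spec A$ of dimension $n\ge2$, where $A$ is a normal
domain graded by non-negative rational numbers, and $A_0=\bbC$. Degrees will be
called {\em weights}. A {\em graded sheaf} is a finitely generated $\bbQ$-graded
$A$-module $M$. Morphisms of graded sheaves preserve weights. We denote by
$M\langle a\rangle$ the module $M$ with all weights decreased by $a$.

Suppose that the weights of $A$ and $M$ lie in $\frac1m\bbZ$. Adjoin to $A$ roots
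of weight $1/m$ of its homogeneous generators and normalize. The result is a
Galois cover of $C$ by the usual cone over a polarized normal projective variety
$(\hat\Sigma,\hat L)$, and $M$ defines a coherent sheaf $\hat M$ on $\hat\Sigma$.
For non-zero torsion-free $M$ put
$$
\deg M=\frac{c_1(\hat M)\cdot\hat L^{n-2}}{m\,\hat L^{n-1}},\qquad
\mu(M)=\frac{\deg M}{\rk M}.
$$
These numbers do not depend on the choices, and
$\mu(M\langle a\rangle)=\mu(M)+a$. For fixed $m$ and bounded rank they have bounded
denominators. Maximal destabilizing subsheaves descend under Galois covers, so the
usual theory of slopes~\cite{HL} carries over to graded sheaves. Namely,
Harder--Narasimhan filtrations exist; their extreme slopes $\mu_{\max}$ and
$\mu_{\min}$ do not change under reflexive pull-back by finite covers of cones;
there are no non-zero morphisms $M\to N$ if $\mu_{\min}(M)>\mu_{\max}(N)$; and
$$
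\mu_{\max}\bigl((M\otimes N)^{**}\bigr)=\mu_{\max}(M)+\mu_{\max}(N).
$$

Now let $L$ be an ample $\bbQ$-divisor on a normal projective variety $\Sigma$,
let $m_P$ be the denominator of the coefficient of a prime divisor $P$ in $L$, and
put $B=\sum(1-1/m_P)P$. We call
$$
C=\Spec\bigoplus_{k\ge0}H^0(\Sigma,\lfloor kL\rfloor)
$$
a {\em Fano cone} if $C$ is of klt type and there is a klt pair
$(\Sigma,\Delta_\Sigma)$ with $\Delta_\Sigma\ge B$ and
$-(K_\Sigma+\Delta_\Sigma)$ ample. Let $q$ be the projection of the punctured cone
to $\Sigma$. The divisor $q^*P$ has multiplicity $m_P$. If a graded reflexive sheaf
of rank one has a rational section of weight zero with divisor $q^*D$, then its
degree is $D\cdot L^{n-2}/L^{n-1}$. We grade differential forms so that $df$ has the
same weight as $f$.

\begin{Lemma}\label{neg}
If $C$ is a Fano cone, then $\mu_{\max}(\Omega_C^{[1]})<0$.
\end{Lemma}

\begin{proof}
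Let $\omega\ne0$ be a rational $p$-form on a normal variety and
$\Theta=\sum\theta_PP$ a $\bbQ$-divisor with $0\le\theta_P\le1$. At a general point
of $P=\{z=0\}$ write $\omega=dz\wedge\alpha+\beta$, where $\alpha$ and $\beta$ do
not involve $dz$. Put
$$
\Div_\Theta\omega=\sum_P\min(\ord_P\alpha+\theta_P,\ \ord_P\beta)\,P .
$$
This divisor increases with $\Theta$. We use the following form of the theorem of
Campana and P\u aun \cite[Theorem~1.3]{CP}, combined with~\cite{BDPP}: {\em if $W$ is
smooth and projective, $\Theta$ has simple normal crossings, $K_W+\Theta$ is
pseudo-effective, and $\omega$ is decomposable, then
$K_W+\Theta-\Div_\Theta\omega$ is pseudo-effective.} Indeed, on an adapted cover this
divisor is the determinant of the quotient of the orbifold cotangent bundle by the
saturated subsheaf that $\omega$ defines.

Choose a big $\Theta\ge\Delta_\Sigma$ such that $(\Sigma,\Theta)$ is klt and
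$K_\Sigma+\Theta\sim_\bbQ0$. Let $\Sigma'\to\Sigma$ be a small
$\bbQ$-factorialization. Apply the quoted result to a log resolution of
$(\Sigma',\Theta)$, with the strict transform of $\Theta$ plus the reduced
exceptional divisor as the boundary, and push forward to $\Sigma'$. We find that
$-\Div_\Theta\omega$, and hence $-\Div_B\omega$, is pseudo-effective on $\Sigma'$.
Since $\Sigma'$ is a Mori dream space \cite[1.3.2]{BCHM}, we get
\begin{equation}\label{eff}
-\Div_B\omega\sim_\bbQ D_\omega\ge0
\end{equation}
for every decomposable $\omega$ on $\Sigma$. The substitution $z=u^{m_P}$ shows
that the divisor of the form $q^*\omega$ on $C$ is $q^*\Div_B\omega$.

Let $F\subset\Omega_C^{[1]}$ be a saturated graded subsheaf of rank $p>0$.
Contraction with the Euler vector field gives an exact sequence of graded sheaves
$$
0\to F'\to F\to I\to0,
$$
where $I$ is an ideal. Either end may vanish, and then it is to be ignored.
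Generically $F'$ is spanned by pull-backs of rational $1$-forms on $\Sigma$. If
$\omega$ is the product of a basis of them, then $q^*\omega$ is a rational section of
weight zero of $\det F'$, with divisor $q^*\Div_B\omega$. By~\eqref{eff},
$\deg F'\le0$. Clearly $\deg I\le0$, so $\deg F\le0$.

Suppose that $\deg F=0$. Then $D_\omega=0$ and $I^{**}=\CO_C$. Hence some reflexive
power of $\det F$ is generated by a section of weight zero. A connected component
$C'$ of the associated cyclic cover is a cone of klt type, quasi-\'etale over $C$.
On $C'$ the sheaf $\det F$ itself has a generator of weight zero. So there is a
non-zero $\bbC^*$-invariant form $\eta\in H^0(C',\Omega_{C'}^{[p]})$.

Reflexive forms pull back functorially under all morphisms between varieties of
klt type \cite[Theorem~5.2]{Ke}. The action extends to a morphism
$a:\bbC\times C'\to C'$. The restriction of $a^*\eta$ to $\{\lambda\}\times C'_\reg$
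equals $\eta$ for $\lambda\ne0$, hence for $\lambda=0$ too. But $a$ maps
$\{0\}\times C'$ to a point. Thus $\eta=0$, a contradiction.
\end{proof}

\section*{\S2. Restriction to a log terminal divisor}

\begin{MainLemma*}
Let $S$ be the zero scheme of a regular function $t$ on a normal variety $Y$.
Suppose that $S$ is reduced and that $(Y,S+\Delta)$ is plt for some $\Delta\ge0$.
Let $E$ be a reflexive sheaf on $Y$ with a connection. If $(E|_S)^{**}$ is
Cohen--Macaulay, then $E|_S$ is reflexive.
\end{MainLemma*}

Here $S$ is normal and of klt type, and $E|_S$ is torsion-free. The variety $Y$ is
smooth along $S_\reg$, so $E|_S$ is locally free with a connection on $S_\reg$ by
Lemma~\ref{free}. The main case is $\dim Y=3$. For it we need three lemmas, in which
we work with analytic germs.

\begin{Lemma}\label{surf}
Let $S$ be a quotient surface singularity and $g:S'\to S$ a proper bimeromorphic
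morphism from a normal surface. If $F$ is a reflexive sheaf on $S'$ with a
connection, then $g_*F$ is reflexive and $R^1g_*F=0$.
\end{Lemma}

\begin{proof}
Write $S=V/\Gamma$ with $V$ smooth and $\Gamma$ finite, and let $\pi:V\to S$ be the
projection. Let $V'$ be the normalization of $V\times_SS'$, with the maps
$h:V'\to V$ and $\pi':V'\to S'=V'/\Gamma$. The sheaf $F_V=\pi^{[*]}(g_*F)^{**}$ has a
connection, so it is locally free. The sheaves $\pi'^{[*]}F$ and $h^*F_V$ have
connections and are horizontally isomorphic away from the exceptional curves. By
Lemma~\ref{free}(ii) they are isomorphic, compatibly with $\Gamma$. Therefore
$F=(\pi'_*h^*F_V)^\Gamma$ and
$$
R^ig_*F=\bigl(\pi_*(F_V\otimes R^ih_*\CO_{V'})\bigr)^\Gamma .
$$
We have $h_*\CO_{V'}=\CO_V$. Also $R^1h_*\CO_{V'}=0$, since this sheaf embeds in the
corresponding sheaf for a resolution of $V'$, and $V$ is smooth. This gives both
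assertions.
\end{proof}

\begin{Lemma}\label{small}
Let $Y$ be a normal threefold germ such that $S=\{t=0\}$ is a quotient surface
singularity. Let $g:Y'\to Y$ be a small proper modification such that $Y'$ and
$S'=\{t\circ g=0\}$ are normal. Let $E$ be a reflexive sheaf on $Y$ with a connection
and $E'=g^{[*]}E$. If $E'|_{S'}$ is reflexive, then so is $E|_S$.
\end{Lemma}

\begin{proof}
As $g$ is small, $E'$ has a connection and $g_*E'=E$. So $E'|_{S'}$ has a connection,
and Lemma~\ref{surf} applies to it. We get an exact sequence
$$
0\to E\xrightarrow{\,t\,}E\to g_*(E'|_{S'})\to R^1g_*E'\xrightarrow{\,t\,}R^1g_*E'\to0 .
$$
By Nakayama's lemma $R^1g_*E'=0$. Hence $E|_S=g_*(E'|_{S'})$, which is reflexive.
\end{proof}

The next lemma belongs to the theory of simultaneous partial resolutions
(see \cite{Sl}, \cite{Pi}, \cite{BM}). We derive it in the form that we need.

\begin{Lemma}\label{simult}
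Let $t:Y\to(\bbC,0)$ be a flat deformation of a Du Val singularity. After a base
change $t=s^k$ there is a small proper modification $Y'\to Y$ such that
$s:Y'\to(\bbC,0)$ is locally on $Y'$ a trivial deformation of a smooth or Du Val
surface germ.
\end{Lemma}

\begin{proof}
Let $G$ be a simple group of the same type as the singularity, with Lie algebra
$\Lg$, Cartan subalgebra $\Lh$, and Weyl group $W$. Let $\chi:\Lg\to\Lh/W$ be the
quotient map and $\CS$ the Slodowy slice at a subregular nilpotent element $e$. By
the Brieskorn--Slodowy theorem \cite[\S8.7]{Sl}, $\chi|_\CS$ is a semiuniversal
deformation of our singularity. So after a base change $Y$ is the germ at $(0,e)$ of
$$
\{(s,v)\in\bbD\times\CS\ |\ \chi(v)=\chi(\gamma(s))\},
$$
where $\bbD$ is a disc and $\gamma:(\bbD,0)\to(\Lh,0)$ is holomorphic. Shrinking
$\bbD$, we may assume that all $\gamma(s)$ with $s\ne0$ have the same centralizer
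$\Ll$. Let $\CN$ be the nilpotent cone of $\Ll$, and $P$ a parabolic subgroup with
Lie algebra $\Ll\oplus\Ln$, where $\Ln$ is the nilradical. Put
$$
Z=\{(s,gP,v)\in\bbD\times G/P\times\Lg\ |\ \Ad(g^{-1})v\in\gamma(s)+\CN+\Ln\},
$$
and let $Y'\subset Z$ be given by the condition $v\in\CS$.

The projection $Y'\to Y$ is proper. It is an isomorphism over $s\ne0$, because there
$Z_s$ maps isomorphically onto $\chi^{-1}(\chi(\gamma(s)))$. Over $s=0$ its fibres are
images of Springer fibres. Such a fibre is a point if $v$ is regular, and has
dimension at most one if $v=e$. So the projection is small.

Locally $Z$ is the product of $\bbD$, a manifold, and the normal variety $\CN$. The
action map $G\times\CS\to\Lg$ is smooth, hence so is $G\times Y'\to Z$. Thus $Y'$ is
normal, and $\partial/\partial s$ lifts locally to a vector field on $G\times Y'$.
Restricting the lift to $\{1\}\times Y'$ and dropping its $G$-component, we lift
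$\partial/\partial s$ locally to $Y'$. The flow of this field trivializes
$Y'\to\bbD$ locally. Finally, the fibres over $s\ne0$ are those of $Y$, and have at
most Du Val singularities.
\end{proof}

\begin{Lemma}\label{three}
In the setting of the Basic Lemma, if $\dim Y=3$, then $E|_S$ is reflexive.
\end{Lemma}

\begin{proof}
Take a small $\bbQ$-factorialization of $Y$ \cite[1.4.3]{BCHM}. The pair remains plt,
so the pull-back of $S$ is normal. By Lemma~\ref{small} we may therefore assume that
$K_Y$ is $\bbQ$-Cartier and $\Delta=0$.

Next we use the following observation. Let $\pi:Y_1\to Y$ be a finite cover such that
$S_1=\{t\circ\pi=0\}$ is normal. Then $E|_S$ is a direct summand of
$\pi_*((\pi^{[*]}E)|_{S_1})$, so it suffices to treat $\pi^{[*]}E$. Taking for $\pi$ a
local index one cover of $K_Y$, we may assume that $S$ is klt and Gorenstein, that is,
smooth or Du Val. In the smooth case $Y$ is smooth and Lemma~\ref{free}(i) applies.

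In the Du Val case make the base change of Lemma~\ref{simult}. It is flat, so the
pull-back of $E$ is reflexive. This pull-back has a connection and the same
restriction to the central fibre. By Lemmas~\ref{small} and~\ref{simult} we may now
assume that $Y=(V/\Gamma)\times\bbD$, where $V$ is a smooth surface and $t$ is the
coordinate on $\bbD$. The reflexive pull-back of $E$ to $V\times\bbD$ is locally free
by Lemma~\ref{free}(i), and the observation finishes the proof.
\end{proof}

We turn to the Basic Lemma itself. We may assume that $Y$ is affine. Consider the exact
sequence
\begin{equation}\label{Q}
0\to E|_S\to(E|_S)^{**}\to Q\to0 .
\end{equation}
The support of $Q$ has codimension at least two in $S$. Suppose that it has a component
of codimension two. Cut $Y$ down to a threefold by general hyperplanes. They meet this
component. The pair remains plt \cite[5.17]{KM}, the sheaves $E$ and $(E|_S)^{**}$
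remain reflexive \cite[1.1.14]{HL}, the connection restricts, and \eqref{Q} remains
exact. Now $Q$ is non-zero and of finite length, which contradicts Lemma~\ref{three}.

The remaining step is a depth argument of the kind used in local Lefschetz theorems
(cf.~\cite{Ko}). Suppose that $Q\ne0$, and localize at a generic point $z$ of its
support. Then $\dim\CO_{S,z}\ge3$, so $(E|_S)^{**}$ has depth at least three at $z$.
From~\eqref{Q} we get
$$
H^1_z(E|_S)=Q_z,\qquad H^2_z(E|_S)=0 .
$$
Since $H^1_z(E)=0$, there is an exact sequence
$$
0\to Q_z\to H^2_z(E)\xrightarrow{\,t\,}H^2_z(E)\to0 .
$$
The ring $\CO_{Y,z}$ has dimension at least four and $E$ is reflexive. Hence
$\depth E_\Lp+\dim\CO_{Y,z}/\Lp\ge3$ for every non-maximal prime $\Lp$. By
Grothendieck's finiteness theorem \cite[VIII.2.3]{SGA}, this implies that $H^2_z(E)$ is
finitely generated. By Nakayama's lemma it vanishes, and so does $Q_z$. This
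contradiction establishes the Basic Lemma.

\section*{\S3. Degeneration of a connection}

In this section $X=\Spec R$ has dimension $n\ge2$, the pair $(X,\Delta)$ is klt,
$x\in X$ is a closed point, and $E$ is a reflexive $R$-module of rank $r>0$ with an
algebraic connection $\nabla$.

By \cite[Lemma~1]{Xu} there is a {\em Koll\'ar component} over $x$. This is a prime
divisor $\Sigma=f^{-1}(x)$ on a modification $f:\tilde X\to X$, isomorphic away from
$x$, such that $(\tilde X,\Sigma+f_*^{-1}\Delta)$ is plt and $-\Sigma$ is $f$-ample. Put
$$
\La_k=\{u\in R\ |\ \ord_\Sigma u\ge k\},\qquad
\CR=\bigoplus_{k\in\bbZ}\La_kt^{-k}\subset R[t,t^{-1}].
$$
We give $R$ weight $0$ and $t$ weight $-1$. The following facts are contained in
\cite[\S2.4]{LX} and \cite[Lemma~2.17]{XZ}. The algebra $\CR$ is finitely generated and
normal. The divisor $C=\{t=0\}$ in $\Spec\CR$ is the Fano cone defined by $\Sigma$ and
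$L=-\Sigma|_\Sigma$, with the different as $\Delta_\Sigma$. The divisor $C$ and the
closure of $\Delta\times\bbC^*$ together form a plt boundary on $\Spec\CR$.

For $m\ge1$ let $\CR_m=\CR[s]$, where $s^m=t$, and $\CX_m=\Spec\CR_m$. Thus $s$ has
weight $-1/m$, the divisor $\{s=0\}$ is again $C$, and its complement is
$X\times\bbC^*$. The cover $\CX_m\to\CX_1$ is ramified only along $C$. So $\CX_m$ and
$s$ satisfy the assumptions that the Basic Lemma makes on $Y$ and $t$.

A {\em lattice of level $m$} is a finitely generated graded reflexive $\CR_m$-submodule
$\Lambda\subset E[s,s^{-1}]$ with $\Lambda[s^{-1}]=E[s,s^{-1}]$. Here $E$ has weight $0$.
The restriction $\Lambda_C=\Lambda/s\Lambda$ is a torsion-free graded sheaf on $C$. The
first half of the next proof is Langton's method~\cite{La}, as used for this purpose by
Chen and Sun~\cite{CS} and by Hada~\cite{Ha}.

\begin{Lemma}\label{lattice}
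There is a lattice $\Lambda$ of some level $m$ such that $\Lambda_C$ is semistable of
slope zero.
\end{Lemma}

\begin{proof}
Lattices of level one exist: take the double dual of the submodule generated by $E$.
For such a lattice let $0=F_0\subset F_1\subset\dots\subset F_l=\Lambda_C$ be the
Harder--Narasimhan filtration, with slopes $\mu_1>\dots>\mu_l$. Let
$\Lambda_i\subset\Lambda$ be the preimage of $F_i$. It is again a lattice, because
$\Lambda_C/F_i$ is torsion-free on $C$.

The numbers $\mu_1-\mu_l$ have bounded denominators, so we can choose $\Lambda$ for which
this number is minimal. We claim that then $\mu_1-\mu_l<1$. Otherwise, the exact sequence
$$
0\to(\Lambda_C/F_1)\langle1\rangle\to(\Lambda_1)_C\to F_1\to0
$$
shows that the slopes of $(\Lambda_1)_C$ lie between $\mu_l+1$ and $\max(\mu_1,\mu_2+1)$.
The length of this interval is less than $\mu_1-\mu_l$, contrary to our choice.

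Thus $a_i=\mu_1-\mu_i\in[0,1)$. Choose $m$ such that all $m\mu_i$ are integers. For
$0\le j<m$ let $i(j)$ be the largest $i$ with $ma_i\le j$, and put
$$
\Lambda'=\bigoplus_{j=0}^{m-1}s^j\Lambda_{i(j)} .
$$
Since $t\Lambda\subset\Lambda_1$, this is an $\CR_m$-module. It is reflexive over $\CR$,
hence over $\CR_m$. So it is a lattice of level $m$, and
$$
\Lambda'_C=\bigoplus_{i=1}^l(F_i/F_{i-1})\langle a_i\rangle
$$
is semistable of slope $\mu_1$. The lattice $s^{-m\mu_1}\Lambda'$ is the required one.
\end{proof}

Fix such a lattice $\Lambda$ and write $\CX=\CX_m$. Let $\CX^0\subset\CX$ be the open set
where the morphism $s$ is smooth and $\Lambda$ is locally free. It contains
$X_\reg\times\bbC^*$, and $C^0=C\cap\CX^0$ is big in $C$. We pull $\nabla$ back to
$X\times\bbC^*$ and denote it by the same letter.

\begin{Lemma}\label{extend}
The connection $\nabla$ extends to a connection on $\Lambda$. Its restriction to $C^0$ is
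flat and has finite monodromy.
\end{Lemma}

\begin{proof}
Consider first the relative connection $\nabla'$, that is, the derivatives along vector
fields that annihilate $s$. It preserves weights. Suppose that it has a pole of order
$k>0$ along $C^0$. Then $s^k\nabla'$ is $\CO_C$-linear modulo $s$, and gives a non-zero
morphism of graded sheaves
$$
\Lambda_C\langle k/m\rangle\to(\Lambda_C\otimes\Omega^{[1]}_C)^{**}.
$$
The source is semistable of positive slope. The target has $\mu_{\max}<0$ by
Lemma~\ref{neg}. This is impossible. So $\nabla'$ is regular on $\CX^0$ and induces a
weight-preserving connection $\nabla^C$ on $\Lambda_C$.

The curvature of $\nabla^C$ is a morphism of graded sheaves
$\Lambda_C\to(\Lambda_C\otimes\Omega^{[2]}_C)^{**}$. It vanishes for the same reason.
The group $\pi_1(C^0)=\pi_1(C_\reg)$ is the regional fundamental group of the vertex, which
is finite by Braun's theorem \cite[Theorem~1]{Br}. Hence $\nabla^C$ has a finite monodromy
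group $\Gamma\subset\GL_r$.

Let $\pi:C_1\to C$ be the quasi-\'etale Galois cover with group $\Gamma$ that kills the
monodromy. After an isogeny the action of $\bbC^*$ lifts to $C_1$, so $C_1$ is a cone. The
lifted action preserves the $r$-dimensional space of horizontal sections of
$\pi^{[*]}\Lambda_C$. Choose a basis $e_1,\dots,e_r$ of weight vectors in this space. These
sections are holomorphic on all of $C_1$ by reflexivity, and algebraic because they are
homogeneous. They form a basis of $\pi^{[*]}\Lambda_C$. This sheaf is semistable of slope
zero, so all $e_i$ have weight zero.

It remains to consider the derivative across $C$. Let $\xi$ be the Euler vector field of
$\CX$, so that $\xi s=-s/m$. Let $\CL$ be the Lie derivative along $\xi$, which multiplies a
homogeneous section by its weight. Since $\nabla$ comes from $X$, we have $\nabla_\xi=\CL$.
Near a point of $C^0$ choose a vector field $\partial$ with $\partial s=1$. The field
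$\eta=\xi+\frac sm\partial$ annihilates $s$ and coincides with $\xi$ along $C$. Therefore
the operator
$$
\tfrac sm\nabla_\partial=\nabla'_\eta-\CL
$$
preserves $\Lambda$ and induces the $\CO_C$-linear endomorphism $\nabla^C_\xi-\CL$ of
$\Lambda_C$. On $C_1$ this endomorphism kills all $e_i$, so it is zero. Thus
$\nabla_\partial$ preserves $\Lambda$.
\end{proof}

\section*{\S4. Proof of the Theorem}

Clearly (b) implies (a).

Assume (c). Take a point $v\in V$ over $x$, with stabilizer $\Gamma_v$ in the Galois group.
Lifting the fibre at $v$ equivariantly, we identify the pull-back of $E$ near $v$ with
$\CO_V\otimes M$ for a $\Gamma_v$-module $M$. The trivial connection descends to the smooth
part of a neighbourhood of $x$, over which the cover is \'etale. This gives (b).

Now assume (a). By Lemmas~\ref{free} and~\ref{alg} we may suppose that we are in the setting
of \S3, and we keep the notation $\CX$, $C$, $\Lambda$, $\Gamma$, $\pi:C_1\to C$ introduced
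there.

The affine homogeneous space $\GL_r/\Gamma$ can be realized as the closed orbit of a vector
$\tau$ in a finite-dimensional $\GL_r$-module $T$. Let $\Lambda^T$ be the reflexive extension
to $\CX$ of the bundle with fibre $T$ associated with $\Lambda|_{\CX^0}$. By
Lemma~\ref{extend} it has a connection. The sheaf
$$
(\Lambda^T|_C)^{**}=(\pi_*\CO_{C_1}\otimes T)^\Gamma
$$
is Cohen--Macaulay, because $C_1$ is of klt type. By the Basic Lemma, $\Lambda^T|_C$ is
reflexive. In particular, $1\otimes\tau$ is a section of $\Lambda^T|_C$. As $\CX$ is affine,
it lifts to a section $\sigma$ of $\Lambda^T$.

We regard $\sigma$ as a $\GL_r$-equivariant map from the frame bundle of $\Lambda|_{\CX^0}$ to
$T$. It induces a morphism $\CX^0\to T\quot\GL_r$, which by normality extends to
$$
\phi:\CX\to T\quot\GL_r .
$$
This morphism sends all of $C$ to the class of $\tau$.

By Luna's slice theorem~\cite{Lu} there is a $\Gamma$-stable locally closed affine subvariety
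$N\subset T$ containing $\tau$ such that $N/\Gamma\to T\quot\GL_r$ is \'etale and
$$
T\times_{T\quot\GL_r}(N/\Gamma)\cong\GL_r\times_\Gamma N .
$$
Let $\CX'=\CX\times_{T\quot\GL_r}(N/\Gamma)$. Over the preimage of $\CX^0$ in $\CX'$, the
section $\sigma$ gives an equivariant map from the frame bundle of $\Lambda$ to
$\GL_r\times_\Gamma N$, and hence to $\GL_r/\Gamma$. In other words, there the structure group
of $\Lambda$ reduces to $\Gamma$.

The morphism $\CX'\to\CX$ is \'etale, and its image is an open set containing $C$. The closure
of the curve $\{x\}\times\bbC^*$ passes through the vertex of $C$. So this image contains a
point $(x,s_0)$ with $s_0\ne0$. The fibre of $\CX$ over $s_0$ is $X$, and $\Lambda$ restricts
to $E$ on it. Thus a connected component $U$ of the fibre of $\CX'$ over $s_0$ is an \'etale
neighbourhood of $x$ such that the structure group of $E$ over $U_\reg$ reduces to $\Gamma$.

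A connected component of this reduction is an \'etale Galois cover of $U_\reg$ on which $E$ is
trivial. The normalization $V$ of $U$ in its function field satisfies (c). This completes the
proof.

\section*{\S5. Applications}

We begin with linear connections, that is, with connections on the tangent sheaf $T_X$.

\begin{Corollary}\label{tangent}
For a variety $X$ of klt type, in particular for a symplectic variety, the following
conditions are equivalent:
\begin{itemize}
\item[(a)] every point has an analytic neighbourhood whose smooth part admits a holomorphic
linear connection{\em;}
\item[(b)] $X$ has only quotient singularities{\em;}
\item[(c)] the sheaf $(S^2\Omega^1_X\otimes T_X)^{**}$ satisfies Serre's condition $S_3$.
\end{itemize}
If $X$ is affine, they hold if and only if $X_\reg$ has an algebraic linear connection. If
$X$ is a cone, they hold if and only if $X\cong\bbC^n/\Gamma$ for a finite linear group
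$\Gamma$.
\end{Corollary}

\begin{proof}
Assume (a) and apply the Theorem to $T_X$. The variety $V$ has a free tangent sheaf, so $K_V$
is Cartier and $V$ is klt. By \cite[Theorem~6.1]{GKKP} it is smooth. This gives (b).
Conversely, a quotient singularity has a smooth quasi-\'etale cover. So (b) implies (a). It
also implies (c), since the sheaf in question is locally a direct summand of a finite direct
image of a vector bundle on a manifold.

Assume (c), with $X$ affine, and denote that sheaf by $F$. Outside a closed subset $Z$ of
codimension at least three, $X$ has quotient singularities \cite[\S9]{GKKP}. By
Lemma~\ref{alg} and symmetrization, torsion-free connections exist Zariski locally on
$X\setminus Z$. They form a torsor under $F$. This torsor is trivial because
$H^1(X\setminus Z,F)=H^2_Z(X,F)=0$. So (a) holds.

The assertion on affine varieties follows from Lemma~\ref{alg}. If $X$ is a cone with a
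quotient singularity at the vertex, then $\Gamma=\pi_1(X_\reg)$ is finite, and the
corresponding cover of $X$ is a cone that is smooth at its vertex. Its coordinate ring is
freely generated by a $\Gamma$-stable graded subspace.
\end{proof}

Next we return to nilpotent orbits and describe all homogeneous vector bundles on them that
have a connection.

\begin{Corollary}
Let $G$ be a simply-connected semisimple group, $G/H$ a covering of a nilpotent orbit, and $M$
an $H$-module. The bundle $G\times_HM$ has a holomorphic connection if and only if the action
of the identity component $H^0$ on $M$ extends to $G$. In that case it has an invariant one.
\end{Corollary}

\begin{proof}
If the action extends, then the bundle is equivariantly trivial on $G/H^0$. Averaging the
trivial connection over $H/H^0$, we get an invariant connection on $G/H$.

For the converse we may assume that the orbit is non-zero. The variety
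$X=\Spec\bbC[G/H^0]$ is a cone with a $G$-fixed vertex $o$, and $G/H^0$ is a big open subset
of it. It is a quasi-\'etale cover of the normalized orbit closure, which is Gorenstein with
rational singularities~\cite{Pa}. So $X$ is klt. Let $E$ be the reflexive extension of
$G\times_{H^0}M$ to $X$. Since $G/H^0$ is simply connected, the regional fundamental group of
$o$ is trivial. By the Theorem, $E$ is free at $o$. Lift its fibre $E(o)$ equivariantly to
$H^0(X,E)$. The map $\CO_X\otimes E(o)\to E$ is an equivariant isomorphism on a $G$-stable open
set containing $o$, and this set contains $G/H^0$. Hence $M\cong E(o)$ as an $H^0$-module.
\end{proof}

For the tangent bundle, Corollary~\ref{tangent} shows that this cone $X$ is smooth, and hence
is a $G$-module with an open orbit. This is the statement from which the classification
in~\cite{PT} is derived.

\begin{Corollary}
Let $D$ be a Weil divisor on a variety $X$ of klt type. The sheaf $\CO_X(D)$ has a connection
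near $x$ if and only if $D$ is $\bbQ$-Cartier at $x$.
\end{Corollary}

\begin{proof}
If $D$ becomes principal on a cover $V\to U$ of degree $d$, then taking the norm shows that
$dD$ is Cartier at $x$. Conversely, a $\bbQ$-Cartier divisor becomes principal on its index one
cover. It remains to apply the Theorem.
\end{proof}

The case $D=K_X$ is the conjecture of~\cite{EG} for singularities of klt type.

\end{document}
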